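\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Disc}{\operatorname{Disc}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{proposition*}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Perfect powers in products of polynomial values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cilleruelo proved that $(1^2+1)(2^2+1)\cdots(N^2+1)$ is a square only for $N=3$.

We show that for every integer polynomial $f$ of odd degree the product $f(1)\cdots f(N)$ is a non-zero square only finitely often. If $f$ is an irreducible cubic, or is irreducible of higher degree with doubly transitive Galois group, the product is a perfect power only finitely often.
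\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Historical overview}
Let $f\in\Z[X]$ be a non-constant polynomial which vanishes at no positive integer, and put
$$F(N)=|f(1)f(2)\cdots f(N)|.$$
For irreducible $f$ one expects that, once $N$ is large, some prime divides $F(N)$ exactly once. Then $F(N)$ is not a powerful number, and in particular not a perfect power. For $f=X$ this follows from Bertrand's postulate, and Erd\H{o}s and Selfridge \cite{ES} proved that no product of two or more consecutive positive integers is a perfect power.

For $f=X^2+1$, Amdeberhan, Medina and Moll \cite{AMM} conjectured that $F(N)$ is not a square when $N>3$, and this was proved by Cilleruelo \cite{C}. Spiegelhalter and Vandehey \cite{SV} showed that $F(N)$ is powerful only finitely often for every monic irreducible quadratic. They also treated certain products of linear and quadratic factors, using the equidistribution of the roots of quadratic congruences to prime moduli \cite{DFI,Toth}.

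In higher degree, G\"urel and Ki\c{s}isel \cite{GK} proved that $F(N)$ is never powerful for $f=X^3+1$. For large $N$ this was extended to $X^\ell+1$ with any odd $\ell$ by Chen, Gong and Ren \cite{CGR}, and to $X^\ell+q^\ell$ by Yang and Zhao \cite{YZ}. All these polynomials have a linear factor. For the irreducible polynomial $X^{2^j}+1$ and large $N$, Baier and Dey \cite{BD} excluded perfect powers of exponent greater than $j2^{j-1}$.

For an arbitrary irreducible $f$ of degree at least 2, Cilleruelo, Luca, Quir\'os and Shparlinski \cite{CLQS} obtained the bound
$$\#\{N\le x: F(N)\text{ is a square}\}\ll x^{11/12}(\log x)^{1/3}.$$
Bounds of this kind for reducible polynomials and higher powers are given in \cite{SV}, where finiteness for general $f$ is left open. We know of no irreducible polynomial of degree at least 3 for which the number of squares has been shown to be finite.

There are two difficulties. In degree at least 3 a prime much larger than $N$ may divide several of the values $f(k)$, so finding a large prime factor of $F(N)$ is no longer enough. Moreover, the square of a prime may divide a single value. This is the obstacle in the problem of squarefree values, which was solved for cubics by Hooley \cite{Hooley} and for quartics only recently \cite{OA}.

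Let $G$ be the Galois group of the splitting field of $f$ over $\Q$. For $\sigma\in G$ let $r(\sigma)$ be the number of roots of $f$ fixed by $\sigma$, counted with multiplicity. We prove that each of these numbers occurs as an exponent in the factorization of $F(N)$.

\begin{theorem*}
Let $f\in\Z[X]$ be non-constant with no positive integer root, let $\sigma\in G$ and let $\epsilon>0$. For every sufficiently large $N$ there are at least $N^{1-\epsilon}$ primes $p$ such that
$$v_p\big(f(1)f(2)\cdots f(N)\big)=r(\sigma).$$
If $f$ has no rational root and $C\ge1$ is fixed, the same holds for $f(M+1)\cdots f(M+N)$, uniformly for integers $M$ with $|M|\le N^C$.
\end{theorem*}

Write $g(f)$ for the greatest common divisor of the numbers $r(\sigma)$. It divides both the degree of $f$ and its number of real roots, counted with multiplicity.

\begin{corollary*}
Let $f\in\Z[X]$ be non-constant with no positive integer root. There is $N_0=N_0(f)$ such that the following hold for all $N\ge N_0$.
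\begin{enumerate}
\item If $F(N)$ is an $e$-th power, then $e\mid g(f)$. In particular, if $f$ has odd degree, then $F(N)$ is not a square.
\item $F(N)$ is not powerful in each of the following cases:
\begin{enumerate}
\item $f$ is irreducible of degree at least $3$ and $G$ is doubly transitive on its roots;
\item $f$ has exactly one real root, and this root is simple;
\item $f=X^d-b$, where $d\ge2$ and the integer $b\ge2$ is not a $d$-th power.
\end{enumerate}
\item If $f$ is an irreducible cubic, then $F(N)$ is not a perfect power.
\end{enumerate}
\end{corollary*}

Thus the finiteness question is settled for squares in every odd degree, and for all perfect powers when $f$ is an irreducible cubic or has the generic Galois group $S_d$, $d\ge3$. Some restriction is needed in even degree, since G\"urel \cite{Gurel} showed that the reducible polynomial $4X^4+1$ gives infinitely many squares.

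We do not settle the question for every irreducible $f$: exponents dividing $g(f)$ remain open in general. For example, for $X^{2^j}+1$ we show that the exponent must divide $2^{j-1}$, but we cannot exclude squares for $X^4+1$.

\subsection{Notation}
The letter $p$ denotes a rational prime and $v_p$ the corresponding valuation. Irreducible means irreducible over $\Q$. For $U\in\Z[X]$ we write $\|U\|$ for the largest absolute value of a coefficient. Constants implied by $O$, $\ll$ and $\asymp$ may depend on the polynomials $f,h$ and on the fixed parameters $s,\eta,C,\epsilon$. They never depend on $M,N,x,y$.

\subsection{Description of the method}\label{method}
We use primes slightly smaller than $N$. For such a prime the integers $1,\dots,N$ form a complete residue system together with a short extra interval. Hence $v_p(F(N))$ is the number of roots of $f$ modulo $p$, unless a root falls into the extra interval, or a root modulo $p^2$ of an irreducible factor falls into $[1,N]$. In both events a root modulo $p^s$ lies in a prescribed interval much shorter than $p^s$. The main work of the paper is to show that this is rare.

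\begin{proposition*}
Let $h\in\Z[X]$ be irreducible of degree $n\ge2$. Fix an integer $s\ge1$ and real numbers $0<\eta<1$, $C\ge1$. There is $c=c(n,s,\eta,C)>0$ with the following property. Suppose that
$$x^{1-1/(2n)}\le y\le x/2,\qquad M\in\Z,\qquad |M|\le x^C.$$
Let $S$ be the number of primes $p\in(x-y,x]$ such that $p^s\mid h(k)$ for some integer $k$ with $|k-M|\le x^{s-\eta}$. Then
$$S\ll yx^{-c}.$$
\end{proposition*}

Let us deduce the Theorem. Put $d=\deg f$ and write $f=\kappa\prod_h h^{e_h}$, where $\kappa\in\Z$ and the $h$ are pairwise non-proportional primitive irreducible polynomials. We treat both assertions together, so either $M=0$, or no $h$ is linear and $|M|\le N^C$.

Let $\vartheta<1$ be the exponent given by Lemma \ref{cheb} below for the splitting field of $f$. Choose $\eta$ with
$$0<2\eta<\min\{\epsilon,\ 1-\vartheta,\ 1/(2d)\},$$
and put $y=N^{1-2\eta}$. By that lemma there are $\gg y/\log N$ primes $p\in(N-y,N]$ whose Frobenius class is the class of $\sigma$. For large $N$ such a prime divides neither $\kappa$ nor the leading coefficient or discriminant of any $h$. So the number $r_h$ of roots of $h$ modulo $p$ is the number of roots of $h$ fixed by $\sigma$, and $\sum_h e_hr_h=r(\sigma)$.

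We discard $p$ if, for some $h$, one of the following holds:
\begin{enumerate}
\item[(i)] $p\mid h(k)$ for some $M<k\le M+y$;
\item[(ii)] $p^2\mid h(k)$ for some $M<k\le M+N$.
\end{enumerate}
If $\deg h\ge2$, we apply the Proposition with $x=N$, taking $s=1$ for (i) and $s=2$ for (ii). It shows that $h$ accounts for $O(yN^{-c})$ discarded primes, for some $c>0$. If $h$ is linear, then $M=0$ and $0<|h(k)|\ll k$ for $k\ge1$, so neither (i) nor (ii) can occur for large $N$. Therefore at least $N^{1-\epsilon}$ primes remain.

Let $p$ be one of them. Since $N-p<y$, no $h(k)$ with $M<k\le M+N-p$ is divisible by $p$. The integers $M+N-p<k\le M+N$ form a complete residue system modulo $p$. So exactly $r_h$ of the corresponding values $h(k)$ are divisible by $p$, and none of them is divisible by $p^2$. We conclude that
$$v_p\big(f(M+1)\cdots f(M+N)\big)=\sum_h e_hr_h=r(\sigma),$$
which proves the Theorem.

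It remains to prove the Proposition. Let $\theta$ be an algebraic integer which is a rational multiple of a root of $h$. To each root modulo $p$ we attach a small element of $\Z[\theta]$, and we group these elements into short segments $\alpha,\alpha+1,\dots,\alpha+T-1$. Along a segment the root is described by a polynomial congruence of the form $U(X)\theta\equiv V(X)\bmod (X+\alpha)$.

This way of describing roots comes from work on the largest prime factor of polynomial values. Heath-Brown \cite{HB} varies one coordinate of a generator while the others are fixed. Dartyge and Maynard \cite[\S5]{DM} and Ermoshin \cite[\S2.3]{E} obtain $U$ and $V$ as cofactors of a multiplication matrix. Lee \cite[Lemma 3.1]{Lee} takes $U$ to be the index of $\Z[\alpha]$ in $\Z[\theta]$.

In large degree those explicit polynomials have coefficients far too large for our purpose. We instead allow $U$ and $V$ to have high degree, find them by the box principle in the manner of Thue and Siegel, and work modulo $(X+\alpha)^s$. Their coefficients are then so small that the resulting congruence modulo $p^s$ becomes an equation. So the roots which lie in the prescribed interval are integer values of a single rational function on the segment, and such values are few.

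\begin{remark}
Taking $s=2$, $\eta=1/2$, $M=0$ and summing over dyadic ranges with $x\ge N^{2/3}$, we see that for some $c'>0$ only $O(N^{1-c'})$ primes $p\le N^{1+c'}$ have their square dividing one of $h(1),\dots,h(N)$. The closest earlier argument known to us is that of Reuss \cite{Reuss}. He obtains a power saving for divisibility by $p^{n-1}$ with $p$ near $N$, by constructing an auxiliary equation on each small box of generators with the approximate determinant method.
\end{remark}

\section{Auxiliary lemmas}

\subsection{Primes in short intervals}
We need the following form of the Chebotarev density theorem, due to Balog and Ono \cite{BO}. The value of the exponent is of no importance here.

\begin{lemma}\label{cheb}
Let $L/\Q$ be a finite Galois extension with group $G$, and let $\mathcal C$ be a conjugacy class of $G$. There is $\vartheta=\vartheta(L)<1$ such that, as $x\to\infty$ with $x^\vartheta\le y\le x$, the number of primes in $(x,x+y]$ with Frobenius class $\mathcal C$ is
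$$\left(\frac{\#\mathcal C}{\#G}+o(1)\right)\frac{y}{\log x}.$$
\end{lemma}

\subsection{The roots of $h$ modulo $p^s$}
From here to the end of Section \ref{s0} we keep the hypotheses of the Proposition. We may assume that $x$ is large.

Let $a$ be the leading coefficient of $h$ and let $\theta$ be a root of the monic polynomial $\tilde h(X)=a^{n-1}h(X/a)\in\Z[X]$. Put $K=\Q(\theta)$ and write $\Nm$ for the norm from $K$ to $\Q$. For $\gamma=\sum_{i<n}b_i\theta^i\in\Z[\theta]$ put $\|\gamma\|=\max|b_i|$. Then $\|\gamma\gamma'\|\ll\|\gamma\|\|\gamma'\|$, and the conjugates $\gamma^{(1)},\dots,\gamma^{(n)}$ are $O(\|\gamma\|)$. We set
$$A=x^{1/n},\qquad \xi=\theta-aM,$$
so that $\|\xi\|\ll x^C$. The next lemma is standard; compare \cite[Lemma 3.1]{Lee}.

\begin{lemma}\label{root}
Suppose that $p\le x$ and $p^s\mid h(k)$. There is a ring homomorphism $\phi:\Z[\theta]\to\Z/p^s\Z$ with the following properties.
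\begin{enumerate}
\item $\phi(\xi)=a(k-M)$.
\item If $\phi(\gamma)\equiv0\bmod p$, then $p\mid\Nm(\gamma)$.
\item There is a non-zero $\beta\in\Z[\theta]$ with $\|\beta\|\le A$ and $\phi(\beta)\equiv0\bmod p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\tilde h(ak)=a^{n-1}h(k)\equiv0\bmod p^s$, the assignment $\theta\mapsto ak$ defines a homomorphism, and (1) holds. The characteristic equation of $\gamma$ shows that $\Nm(\gamma)\in\gamma\Z[\theta]$, which gives (2).

There are $(\lfloor A\rfloor+1)^n>p$ elements of $\Z[\theta]$ with all coordinates in $[0,A]$. Two of them have the same image modulo $p$, and their difference satisfies (3).
\end{proof}

\subsection{Counting elements of given norm}

\begin{lemma}\label{norm}
For any integer $m\ge x/4$ there are $O(x^\epsilon)$ elements $\gamma\in\Z[\theta]$ with $\|\gamma\|\le2A$ and $|\Nm(\gamma)|=m$.
\end{lemma}

\begin{proof}
The conjugates of such a $\gamma$ are $O(A)$ and their product has absolute value at least $A^n/4$. So they all have absolute value $\asymp A$, and $m\ll x$. The ring of integers of $K$ has $O(m^\epsilon)$ ideals of norm $m$. If two of our elements generate the same ideal, their quotient is an algebraic integer of $K$ with bounded conjugates, and there are $O(1)$ of these.
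\end{proof}

\subsection{A pair of auxiliary polynomials}
Define
\begin{equation}\label{D}
D=\left\lceil \frac{2ns(C+s)}{\eta}\right\rceil.
\end{equation}

\begin{lemma}\label{aux}
Let $\alpha\in\Z[\theta]$ with $\|\alpha\|\le2A$. There are $U,V\in\Z[X]$ of degree at most $D$, not both zero, such that
$$\|U\|\le x^{3\eta/4},\qquad \|V\|\le x^{s-\eta/4},$$
and $(X+\alpha)^s$ divides $U(X)\xi-V(X)$ in $\Z[\theta][X]$.
\end{lemma}

\begin{proof}
Consider all pairs $U=\sum_{l\le D}u_lX^l$, $V=\sum_{l\le D}v_lX^l$ with integer coefficients
$$0\le u_l\le x^{3\eta/4},\qquad 0\le v_l\le x^{s-\eta/4}.$$
There are at least $x^{(s+\eta/2)(D+1)}$ of them. For each pair we expand
$$U(X)\xi-V(X)=\sum_{i=0}^D w_i(X+\alpha)^i,\qquad w_i=\sum_{l=i}^D\binom li(-\alpha)^{l-i}(u_l\xi-v_l).$$
Here $w_i\in\Z[\theta]$ and $\|w_i\|\ll A^Dx^{C+s}$. The vector $(w_0,\dots,w_{s-1})$ has $ns$ integer coordinates, so the number of values it can take is
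$$\ll\big(A^Dx^{C+s}\big)^{ns}=x^{sD+ns(C+s)}\le x^{(s+\eta/2)D}$$
by \eqref{D}. For large $x$ two different pairs therefore give the same vector. Their difference has $w_0=\dots=w_{s-1}=0$, as required.
\end{proof}

\section{Preliminaries of the proof}\label{prelim}

Let $\mathcal P$ be the set of primes counted by $S$. For each $p\in\mathcal P$ we choose one integer $k$ with $p^s\mid h(k)$ and $|k-M|\le x^{s-\eta}$, and put $z_p=a(k-M)$. We also choose $\phi_p$ and $\beta_p$ as in Lemma \ref{root}. Thus
\begin{equation}\label{data}
\phi_p(\xi)=z_p,\qquad z_p\ll x^{s-\eta},\qquad \phi_p(\beta_p)\equiv0\bmod p,\qquad \|\beta_p\|\le A.
\end{equation}
The norm of $\beta_p$ is non-zero, divisible by $p$ and $O(x)$. As $p>x/2$, we have
\begin{equation}\label{jp}
|\Nm(\beta_p)|=j_pp\quad\text{with an integer } 1\le j_p\ll1.
\end{equation}
For large $x$ this makes $p$ the largest prime factor of $\Nm(\beta_p)$. Hence the map $p\mapsto\beta_p$ is injective.

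For $\gamma\in\Z[\theta]$ let
$$\Disc(\gamma)=\prod_{i<j}\big(\gamma^{(i)}-\gamma^{(j)}\big)^2.$$
This is a rational integer, and it is unchanged when an integer is added to $\gamma$. We write
$$S=S_0+S_1,$$
where $S_0$ counts the primes $p\in\mathcal P$ with $|\Disc(\beta_p)|\le x^{1/(4n)}$, and $S_1$ counts the others.

Finally put
$$\delta=\frac1{8n^3D^2},\qquad T=\lfloor x^\delta\rfloor.$$
Since $D\ge1/\eta$ and $\delta<1/(2n)$, we have
\begin{equation}\label{T}
T\le A,\qquad T^D\le x^{\eta/8},\qquad T^{n^2D^2}\le x^{1/(8n)},\qquad TA^{n-1}=o(y).
\end{equation}
By a \emph{segment} we mean a set $\{\alpha+t:t\in\Z,\ 0\le t<T\}$, where $\alpha=\sum_{i<n} b_i\theta^i\in\Z[\theta]$ and $T\mid b_0$. The segments form a partition of $\Z[\theta]$, and $\Disc$ is constant on each of them. We call a segment \emph{occupied} if it contains some $\beta_p$. Every element $\gamma$ of an occupied segment satisfies $\|\gamma\|\le A+T\le2A$.

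\section{Bounding $S_1$}

We first count the occupied segments, and then the primes belonging to one segment.

\begin{lemma}\label{segments}
The number of occupied segments is $O(yx^\epsilon/T)$.
\end{lemma}

\begin{proof}
An element of an occupied segment has the form $\gamma=\beta_p+t$ with $|t|<T$. By \eqref{jp} and \eqref{T},
$$|\Nm(\gamma)|=j_pp+O(TA^{n-1})=j_pp+o(y).$$
Since $x-y<p\le x$ and $j_p\ll1$, there are only $O(y)$ possible values for $|\Nm(\gamma)|$, and all are at least $x/4$. By Lemma \ref{norm} the union of the occupied segments has $O(yx^\epsilon)$ elements. The segments are disjoint and have $T$ elements each.
\end{proof}

\begin{lemma}\label{one}
A segment on which $|\Disc|>x^{1/(4n)}$ contains $O(x^\epsilon)$ of the elements $\beta_p$.
\end{lemma}

\begin{proof}
We may assume that the segment is occupied. Let $\alpha$ be its first element, and take $U,V$ from Lemma \ref{aux}.

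Suppose that $\beta_p=\alpha+t$ with $0\le t<T$. Then $\beta_p^s$ divides $U(t)\xi-V(t)$ in $\Z[\theta]$. By \eqref{data} we have $\phi_p(\beta_p^s)=0$, so applying $\phi_p$ gives
$$U(t)z_p-V(t)\equiv0\bmod p^s.$$
On the other hand, \eqref{data} and \eqref{T} give
$$U(t)z_p-V(t)\ll T^D\big(x^{3\eta/4}x^{s-\eta}+x^{s-\eta/4}\big)\ll x^{s-\eta/8}.$$
Since $p^s>(x/2)^s$, it follows for large $x$ that
\begin{equation}\label{eq}
U(t)z_p=V(t).
\end{equation}

If $U=0$, then $V\ne0$, and \eqref{eq} leaves at most $D$ values of $t$. So assume that $U\ne0$. At most $D$ values of $t$ are roots of $U$. It is therefore enough to bound the size of the set $\mathcal T$ of integers $0\le t<T$ such that $U(t)\ne0$ and $\alpha+t=\beta_p$ for some $p\in\mathcal P$. Different elements of $\mathcal T$ correspond to different primes.

Let $W\in\Z[X]$ be a primitive polynomial which is a greatest common divisor of $U$ and $V$ in $\Q[X]$. Put $U_1=U/W$ and $V_1=V/W$. These polynomials lie in $\Z[X]$ and are coprime in $\Q[X]$. By the multiplicativity of the Mahler measure, $\|U_1\|\ll\|U\|$ and $\|V_1\|\ll\|V\|$. For $t\in\mathcal T$ we have $W(t)\ne0$, so
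\begin{equation}\label{eq1}
U_1(t)z_p=V_1(t).
\end{equation}

\emph{Case 1: $U_1$ is not constant.} Then $V_1\ne0$, and the resultant $R$ of $U_1$ and $V_1$ is a non-zero integer with $|R|\le x^{O(1)}$. It belongs to the ideal of $\Z[X]$ generated by $U_1$ and $V_1$, so \eqref{eq1} shows that $U_1(t)\mid R$ for all $t\in\mathcal T$. The integer $R$ has $O(x^\epsilon)$ divisors, and $U_1$ takes each value at most $D$ times. Hence $\#\mathcal T\ll x^\epsilon$.

In the remaining cases $U_1$ is a non-zero integer $u$. We put
$$\omega=u\xi-V_1(-\alpha)\in\Z[\theta].$$

\emph{Case 2: $U_1=u$ and $\omega\ne0$.} For $t\in\mathcal T$ we have $\phi_p(-\alpha)\equiv t\bmod p$, whence
$$\phi_p(\omega)\equiv uz_p-V_1(t)=0\bmod p.$$
By Lemma \ref{root}, $p$ divides $\Nm(\omega)$. This is a non-zero integer of size $x^{O(1)}$, so it has $O(1)$ prime factors exceeding $x/2$. Hence $\#\mathcal T\ll1$.

\emph{Case 3: $U_1=u$ and $\omega=0$.} Here $\xi=Q(-\alpha)$, where $Q=V_1/u\in\Q[X]$ has degree at most $D$. By \eqref{eq1}, $Q$ takes integer values on $\mathcal T$. Suppose that $\mathcal T$ contains $D+1$ elements $t_0<\dots<t_D$. Lagrange interpolation shows that $\Delta Q\in\Z[X]$, where
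$$\Delta=\prod_{i<j}(t_j-t_i)\le T^{D^2}.$$
Therefore $\Delta\theta=\Delta Q(-\alpha)+\Delta aM$ belongs to $\Z[\alpha]$. So $\alpha$ generates $K$, and $\Z[\Delta\theta]$ has finite index in $\Z[\alpha]$. Comparing the discriminants of these two orders and using \eqref{T}, we get
$$|\Disc(\alpha)|\le|\Disc(\Delta\theta)|=\Delta^{n(n-1)}|\Disc(\theta)|\ll x^{1/(8n)}.$$
For large $x$ this contradicts the hypothesis of the lemma. Hence $\#\mathcal T\le D$.
\end{proof}

Since $p\mapsto\beta_p$ is injective, Lemmas \ref{segments} and \ref{one}, both with $\epsilon=\delta/4$, give
\begin{equation}\label{S1}
S_1\ll \frac{yx^{\delta/2}}{T}\ll yx^{-\delta/2}.
\end{equation}

\section{Bounding $S_0$}\label{s0}

The function $\Disc(b_0+b_1\theta+\dots+b_{n-1}\theta^{n-1})$ is a form of degree $n(n-1)\ge2$ in $b_0,\dots,b_{n-1}$. It is not identically zero, because $\Disc(\theta)\ne0$. So for every integer $m$ the polynomial $\Disc-m$ is non-zero, and it has $O(A^{n-1})$ integer zeros in the box $[-A,A]^n$, uniformly in $m$. Summing over $|m|\le x^{1/(4n)}$ and recalling that $y\ge x^{1-1/(2n)}$, we find
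$$S_0\ll A^{n-1}x^{1/(4n)}=x^{1-3/(4n)}\le yx^{-1/(4n)}.$$
Together with \eqref{S1} this gives $S\ll yx^{-c}$ with
$$c=\frac\delta2=\frac1{16n^3D^2}.$$
The Proposition is proved, and with it the Theorem.

\section{Proof of the Corollary}

\subsection{Part (1)}
For large $N$ the Theorem provides, for each of the finitely many $\sigma\in G$, a prime with $v_p(F(N))=r(\sigma)$. If $F(N)$ is an $e$-th power, then $e$ divides every $r(\sigma)$, and so $e\mid g(f)$. The identity element gives $r(\sigma)=\deg f$.

\subsection{Part (2)}
We must find a prime with $v_p(F(N))=1$, and by the Theorem it suffices to find $\sigma$ with $r(\sigma)=1$.

In case (a) the stabilizer of a root acts transitively on the other roots, of which there are at least two. By Jordan's theorem it contains an element $\sigma$ fixing none of them, and then $r(\sigma)=1$. In case (b) we embed the splitting field in $\C$ and take $\sigma$ to be complex conjugation. This also covers case (c) when $d$ is odd.

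For even $d$ we use the second assertion of the Theorem. Let $f$ be any even polynomial without rational roots. Then
$$\prod_{k=-N}^Nf(k)=f(0)F(N)^2,\qquad f(0)\ne0.$$
We apply the Theorem to this block of $2N+1$ values and omit the primes dividing $f(0)$. For every $\sigma\in G$ and all large $N$ we obtain primes with
\begin{equation}\label{half}
v_p(F(N))=r(\sigma)/2.
\end{equation}
The polynomial in (c) has no rational root, and for even $d$ it has exactly two real roots, both simple. Taking $\sigma$ to be complex conjugation in \eqref{half} completes this case.

\begin{remark}
For $f=X^{2^j}+1$ with $j\ge1$, the identity element in \eqref{half} gives primes with $v_p(F(N))=2^{j-1}$. This proves the assertion made after the Corollary.
\end{remark}

\subsection{Part (3)}
Let $f=a_3X^3+a_2X^2+a_1X+a_0$ be irreducible. By part (1) we need only show that $F(N)$ is not a cube for large $N$. We use two classical facts.

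The first is the Chebyshev--Nagell estimate \cite{Nagell}: for any fixed $B\ge1$,
\begin{equation}\label{small}
\sum_{p\le BN}v_p(F(N))\log p=N\log N+O(N).
\end{equation}
The second is due to Hooley \cite{Hooley}, and was sharpened by Helfgott \cite{Helfgott}: the number of $k\le N$ such that $p^2\mid f(k)$ for some prime $p>N$ is $o(N)$.

Fix $B>3|a_3|+|a_2|$ so large that $|f(k)|<(BN)^3$ whenever $1\le k\le N$. Let $p>BN$. Then $p^3$ divides none of $f(1),\dots,f(N)$.

We claim that, for large $N$, the prime $p$ divides at most two of these values. If it divided $f(k_1),f(k_2),f(k_3)$ with distinct $k_i\le N$, these would be the three roots of $f$ modulo $p$. Then $p$ would divide $a_3(k_1+k_2+k_3)+a_2$. This integer is less than $p$ in absolute value, so it would vanish. Hence $k_1\le|a_2|$ and $p\le|f(k_1)|\ll1$, which is false.

Suppose now that $F(N)$ is a cube. By the above, every prime $p>BN$ dividing $F(N)$ has $v_p(F(N))=3$, and satisfies $p^2\mid f(k)$ for some $k\le N$. Each $k$ arises in this way from at most one prime. By Hooley's result there are $o(N)$ such primes, so they contribute $o(N\log N)$ to $\log F(N)$. With \eqref{small} we obtain
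$$\log F(N)=(1+o(1))N\log N.$$
But $f$ is cubic, so $\log F(N)=(3+o(1))N\log N$. This is a contradiction for large $N$, and the Corollary is proved.

\end{document}
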